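\documentclass{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\K{\mathbb K}\def\V{\mathbb V}
\def\cT{\mathcal T}\def\cA{\mathcal A}\def\cL{\mathcal L}\def\cC{\mathcal C}
\def\sL{\mathsf L}\def\sM{\mathsf M}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The colored Jones polynomial detects torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the colored Jones polynomial distinguishes every torus knot, and
more generally every link of an irreducible plane curve singularity, from all
other knots. The main step is an annulus theorem: if the linear term in the degree
of the colored Jones polynomial vanishes, then the knot is a torus knot or a
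cable. As an application, these singularity links are characterized by their finite
type invariants, and also by the unified quantum invariants of their surgeries.
\end{abstract}

\maketitle

\section*{Introduction}

The colored Jones polynomial $J_K(n)$ of a knot $K\subset S^3$ is the building
block of the Witten--Reshetikhin--Turaev invariants and of Habiro's unified
invariant \cite{Ha1}. Beliakova and L\^e \cite{BL} showed that, conversely, the
unified invariants of infinitely many integral surgeries on $K$ determine $J_K$.
This leads to the question of which knots are determined by $J_K$. For the unknot
they quote an announcement of Andersen; see also the preprint \cite{CC}. Neither is
used here.

To our knowledge, no nontrivial knot has been shown to be determined by its colored
Jones polynomial. Kalfagianni \cite{Kal} proved that torus knots would be, if the
strong slope conjecture of \cite{KT} held. Khovanov homology is known to detect
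the unknot, the trefoils and the cinquefoils \cite{KM,BS,BHS}.

For co--prime $p$ and $r\ge2$, let $C_{p,r}$ be the $(p,r)$--cable of a knot $C$,
with winding number $r$. Its {\em cabling slope} is $pr$. We count torus knots as
cables. A knot is {\em algebraic} if it is the link of an irreducible plane curve
singularity. Equivalently \cite{EN}, it occurs in a sequence in which $K_0$ is the
unknot and
$$K_i=(K_{i-1})_{p_i,r_i},\qquad p_1\ge 2,\qquad p_{i+1}>r_{i+1}p_ir_i .$$

\begin{theorem}\label{main}
Let $K'$ be a torus knot or, more generally, an algebraic knot or the mirror image
of one. If $J_K(n)=J_{K'}(n)$ for infinitely many $n$, then $K$ is isotopic to
$K'$. In particular, finite type invariants distinguish $K'$ from every other knot.
\end{theorem}

Theorem \ref{main} comes from a statement about all knots. By \cite{Ga2}, the top
degree of $J_K(n)$ is a quadratic quasi--polynomial for large $n$. For the unknot
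it equals $(n-1)/2$.

\begin{theorem}\label{annulus}
Let $K$ be a nontrivial knot, and suppose that
$$\deg J_K(n)=-\frac{s}{4}\,n^2+\frac{\beta}{2}\,n+\gamma$$
for all $n$ in an infinite arithmetic progression. Then $\beta\le0$. If
$\beta=0$, then $K$ is a cable with cabling slope $s$. In particular, $\beta<0$ for
every hyperbolic knot.
\end{theorem}

Both assertions are predicted by the strong slope conjecture. The inequality
settles the unknot, which is the base of our induction. All other cases rest on the
second assertion, which produces an essential annulus from a property of $J_K$.
That assertion also applies to cables of general knots.

\begin{theorem}\label{cables}
Let $C$ be a knot with nontrivial Alexander polynomial, let $r\ge2$, and let $p$ be
sufficiently large and co--prime with $r$. Then every knot with the colored Jones
polynomial of $C_{p,r}$ has the form $C'_{p,r}$ with $J_{C'}=J_C$.
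\end{theorem}

Let $M(K,a)$ be the result of $a$--surgery on $K$, and $I_M$ the unified invariant
as in \cite{BL}.

\begin{theorem}\label{surgery}
Let $K'$ be as in Theorem \ref{main}. If $I_{M(K,a)}=I_{M(K',a)}$ for infinitely
many $a\in\Z$, then $K$ is isotopic to $K'$.
\end{theorem}

To prove Theorem \ref{annulus} we triangulate the knot exterior and run parallel
strands along the edges. Each tetrahedron gives a three--term relation among the
resulting invariants. Eliminating the interior edges gives a recursion for $J_K$,
and the roots of its leading coefficient are controlled by Euler characteristics of
normal surfaces. We do not show that these surfaces are essential in general.
Instead, the triangulation and the boundary curve are chosen so that no
inessential sphere or annulus can occur.

Several ingredients are taken from earlier work. Skeins with highest weight ends
appear in \cite{Mu,LP,BJ}. Our three--term relations are a form of Dimofte's
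quantization \cite{Di} of the gluing equations \cite{NZ}, which was related to
skein modules in \cite{GY,PP}. Euler characteristics of normal surfaces enter the
3D index in a similar way \cite{GHRS}. The passage from peripheral skeins to
recursions comes from \cite{FGL,Ga1}. The elimination is modeled on Kashiwara's proof
that the roots of a $b$--function are negative \cite{Kas}. The $A$--polynomial is
not used; for the failure of the AJ conjecture see \cite{LLS}.

\section{Quantum invariants}

We put $q=A^4=e^h$ and $[n]=(q^{n/2}-q^{-n/2})/(q^{1/2}-q^{-1/2})$. Let
$\K\subset\C((h))$ be the field generated over $\C$ by all $A^x$, $x\in\R$. We write
$\deg$ and $\ord$ for the highest and the lowest exponent of $q$, extended to $\K$
in the usual way.

\subsection{The colored Jones polynomial}
Knots are $0$--framed, $n$ is the dimension of the color, the unknot has
$J_U(n)=[n]$, and $J_K(-n)=-J_K(n)$. A positive twist of the framing contributes
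$q^{(n^2-1)/4}$. The coefficient of $h^j$ in $J_K(n)$ is a finite type invariant
and a polynomial in $n$ \cite{MM}. The sequence $J_K$ determines the Alexander
polynomial $\Delta_K$ \cite{BG}. For cables one has \cite{Mo}
\begin{equation}\label{cable}
q^{pr(n^2-1)/4}J_{C_{p,r}}(n)=\sum_{j=-(n-1)/2}^{(n-1)/2}q^{pj(rj+1)}J_C(2rj+1).
\end{equation}

\subsection{Skeins on the boundary torus}\label{torus}
Let $X$ be the exterior of $K$ and $T=\partial X$. We use the following facts from
\cite{FG,FGL,Ga1}. The Kauffman bracket skein algebra of $T$ embeds into a quantum
torus with basis $e_\delta$, $\delta\in H_1(T)$. A simple curve $\delta$ goes to
$e_\delta+e_{-\delta}$. A skein meeting $\delta'\times[0,1]$ in at most $d$ points
involves only those $e_\delta$ with $|\delta\cdot\delta'|\le d$. If a skein $Q$ is
placed near $T$ and $K$ is colored by $n$, the resulting invariant is $(QJ_K)(n)$.
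Here, for $\delta$ equal to $a$ longitudes plus $b$ meridians,
\begin{equation}\label{action}
(e_\delta f)(n)=\pm q^{b(2n+a)/4}f(n+a),
\end{equation}
with the minus sign for the longitude and for the meridian.

Given a primitive class $\lambda$, put $\sL=e_\lambda$ and choose $\sM=e_\mu$ with
$\sL\sM=q^{1/2}\sM\sL$. A skein meeting $\lambda\times[0,1]$ in at most $d$ points
has the form
\begin{equation}\label{Q}
Q=\sum_{|j|\le d}\sM^jp_j(\sL).
\end{equation}
Replace $X$ by a solid torus $Y$ with meridian $\lambda$. Its skein module is
$\K[z]$, where $z$ is the core, framed parallel to $\mu$. For $m\ge1$,
\begin{equation}\label{top}
p_d(-q^{m/2})=\text{the coefficient of $z^{m-1+d}$ in $Q\,z^{m-1}$}.
\end{equation}
To see this, regard $Y$ as the exterior of the unknot. Then $z^j$ gives the sequence
$(-q^{n/2}-q^{-n/2})^j[n]$, and one compares the highest powers of $q^{n/2}$ using
\eqref{action}.

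From now on $K$ is nontrivial and $\lambda$ has slope $s\in\Q$. A polynomial $b(x)$
is called {\em good} if it is a nonzero scalar times a product of factors
$$x^m-c\,q^{m\rho},\qquad m\ge1,\quad c\in\C^*,\quad \rho\le0,$$
where we require $\rho<0$ unless $K$ is a cable with cabling slope $s$.

\begin{proposition}\label{recursion}
There is a skein $Q$ of the form \eqref{Q} with $QJ_K=0$, such that $p_d(\sL)$ is a
power of $\sL$ times a good polynomial in $\sL^2$.
\end{proposition}

The proof occupies Sections \ref{triang}--\ref{elim}.

\subsection{Proof of Theorem \ref{annulus}}

\begin{lemma}\label{noether}
Let $R$ be a left Noetherian $\K$--algebra of operators on a vector space. Let
$y\in R$ be an invertible operator with $yR=Ry$, and let $L$ be an operator with
$Ly=\theta^{-1}yL$, $\theta\in\K^*$. Let $N$ be a finitely generated, $L$--stable
$R$--submodule with $b(L)N\subset yN$. If $x\in N$ and $N'=\bigcup_iy^{-i}Rx$ is
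$L$--stable, then $\prod_{i=0}^{l}b(\theta^iL)\,x\in yRx$ for some $l$.
\end{lemma}

\begin{proof}
The module $N\cap N'$ is finitely generated, so it lies in some $y^{-l}Rx$. Since
$b(\theta^iL)y^i=y^ib(L)$, the product sends $x$ into
$y^{l+1}N\cap N'=y^{l+1}(N\cap N')$.
\end{proof}

Let $P$ be the step of the progression in Theorem \ref{annulus}, let $v>0$ be the
denominator of $s$, and put $f(n)=q^{sn^2/4}J_K(n)$. Let $L$ be the shift
$n\mapsto n+1$, and $y$ multiplication by $q^{-n/2v}$. Conjugation by $q^{sn^2/4}$
replaces $b$ by $b-sa$ in \eqref{action}. With $\lambda$ suitably oriented, it turns
$\sL$ into $\pm L^v$ and $\sM$ into a scalar multiple of $y^{-1}L^a$ for some $a$.
So Proposition \ref{recursion} gives
$$p(L)f\in yN,\qquad N=\K\la y,L^{\pm1}\ra f,$$
where the roots of $p$ have the form $c\,q^{\rho/2v}$, with $\rho$ as in a good
polynomial. Hence $p(L)N\subset yN$.

Define $b$ by $b(L^P)=\prod_{\omega^P=1}p(\omega L)$. Apply Lemma \ref{noether} to
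$R=\K\la y,L^{\pm P}\ra$ and the operator $L^P$, with $\theta=q^{P/2v}$. We obtain
$$\sum_i a_iL^{Pi}f\in yRf .$$
All roots of $\sum a_ix^i$ have degree $\le0$, and degree $<0$ unless $K$ is a cable
with slope $s$. On the progression, the right hand side has degree at most
$\beta n/2-n/2v+O(1)$. The $i$--th term on the left has degree
$\beta n/2+\gamma+\deg a_i+P\beta i/2$. So the maximum of $\deg a_i+P\beta i/2$ is
attained at least twice, which means that $\sum a_ix^i$ has a root of degree
$P\beta/2$. \qed

\section{Triangulations without trivial annuli}\label{triang}

\subsection{The triangulation}
Given a triangulation of $T$, let $\Theta$ be a theta graph in its dual
$1$--skeleton such that $T\setminus\Theta$ is a disc. Let $\lambda_1,\lambda_2$ be
two cycles of $\Theta$, oriented so as to agree on their common arc. Their sum is a
normal simple closed curve $\lambda$. It runs twice along the common arc, in the same
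direction, and once along each of the other two arcs. This double passage is what
excludes boundary--parallel annuli.

\begin{lemma}\label{tri}
There are a simplicial triangulation $\cT$ of $X$ with all vertices on $T$, and a
curve $\lambda$ as above of slope $s$, with the following property. There is no
normal sphere, and no boundary--parallel normal annulus bounded by two copies of
$\lambda$.
\end{lemma}

\begin{proof}
{\em Step 1.} The manifold $X$ is irreducible and $\partial$--irreducible. By
\cite[Section 5]{JR} it has a generalized triangulation $\cT_0$ with one vertex,
lying on $T$, and without normal spheres. By Haken finiteness there is a maximal
family of disjoint boundary--parallel normal tori, no two of them normally isotopic.
Let $T_1$ be the one farthest from $T$. It bounds a copy $X_1$ of $X$, and every
boundary--parallel normal torus in $X_1$ is normally parallel to $T_1$.

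The faces of $\cT_0$ cut $X_1$ into truncated tetrahedra, truncated prisms and
product blocks. Let $\Sigma$ be the dual spine. It meets these cells in a cone over
the complete graph on four vertices, in a tripod times an interval, and in a disc,
respectively. A point of $\Sigma$ has four, three or two preimages in $T_1$. We
realize $X\cong X_1$ as the thickening of $\Sigma$ in which the fiber over each
point is the simplex spanned by its preimages.

Take a fine simplicial triangulation of $\Sigma$. Consider the cells
$\sigma\times\tau$, where $\tau$ is a simplex of $\Sigma$ and $\sigma$ is a face of
the fiber over the interior of $\tau$. They form a polyhedral complex. Let $\cT$ be
a simplicial subdivision without new vertices. The boundary $T$ is the union of the
cells with $\sigma$ a point. So all vertices lie on $T$, and
\begin{equation}\label{full}
\text{a triangle with two edges in $T$ lies in $T$.}
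\end{equation}
If the triangulation of $\Sigma$ is fine enough, any prescribed theta graph is
isotopic into the dual $1$--skeleton of $T$. Thus we can arrange that $\lambda$ has
slope $s$.

{\em Step 2.} Let $S$ be a closed normal surface of $\cT$. It has weight $0$ on
boundary edges, so in a triangle with one boundary edge the other two weights agree.
Hence the weight is constant on the interior edges of the interval bundle over each
$2$--stratum of $\Sigma$. A normal surface is determined by its edge weights. So $S$
is normally isotopic to a surface that meets each $\sigma\times\tau$ in a system of
normal points, arcs or discs of $\sigma$, multiplied by $\tau$.

In $X_1$ this surface consists of triangles and quadrilaterals in the truncated
tetrahedra, and of discs parallel to those of $T_1$ in the other cells. It is
therefore normal for $\cT_0$. It follows that $S$ is not a sphere. If $S$ is a
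boundary--parallel torus, all its weights on interior edges are $2$, so $S$ is
normally isotopic to the frontier $T_0$ of a small regular neighborhood $N(T)$.

{\em Step 3.} Suppose $\cA$ is a boundary--parallel normal annulus bounded by two
copies $\lambda',\lambda''$ of $\lambda$. Let $W$ be the solid torus between $\cA$
and $T$. The frontier of a neighborhood of $T\cup W$ is a boundary--parallel torus.
It is incompressible and $\cA$ is normal, so it can be normalized by an isotopy
missing $T\cup W$ (the barrier argument of \cite[Section 3]{JR}). By Step 2 we may
therefore assume that $\cA\subset N(T)$.

Let $e$ be a boundary edge and $f$ an interior face containing $e$. Each point of
$\cA\cap e$ is the end of a normal arc in $f$, which cuts off one end of $e$. Call
the direction towards that end the {\em spin} of the point.

The spin does not depend on $f$. Indeed, by \eqref{full}, in a tetrahedron between
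two such faces $T_0$ has a quadrilateral parallel to $e$. So the discs of $\cA$ that
meet $e$ there are triangles.

The spin coorients $\lambda'$ and $\lambda''$. Indeed, an arc of $\partial\cA$ that
cuts off a vertex $v$ of a boundary face belongs to a triangle or to a
quadrilateral. Both its ends spin towards $v$ in the first case, and away from $v$
in the second.

On an edge $vv'$ the points spinning towards $v$ precede those spinning towards
$v'$. Some edge meets $\partial\cA$ in the order
$\lambda',\lambda'',\lambda',\lambda''$, always in the same direction. Hence
$\lambda'$ and $\lambda''$ are cooriented in the same way, and the cocycle dual to
$\partial\cA$ is nonzero in $H^1(T)$.

On the other hand, all interior edges at a vertex $v$ meet $\cA$ in the same number
$g(v)$ of points near $v$. This is clear for two interior edges at $v$ in a common
face, and by \eqref{full} the interior vertices of the link of $v$ span a connected
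subcomplex. Counting arcs in an interior face over $vv'$ shows that $g(v)-g(v')$ is
the number of points spinning towards $v$ minus the number spinning towards $v'$.
So the cocycle is a coboundary, a contradiction.
\end{proof}

\subsection{Euler characteristic}
Fix $\cT$ and $\lambda$ as in Lemma \ref{tri}. Let $E$ be the set of edges,
$E_\partial$ the set of boundary edges, and $\delta_e$ the standard basis of $\Z^E$.
Let $w^\lambda\in\Z^{E_\partial}$ be the vector of edge weights of $\lambda$.

In each tetrahedron $t$, number the three pairs of opposite edges by $j\in\Z/3$. Let
$a_{t,j}$ be the sum of the two $\delta_e$ of type $j$. For $w\in\Q^E$ put
$$h_t(w)=\max_j\la a_{t,j},w\ra,\qquad
\chi(w)=\sum_{e\notin E_\partial}w_e+\frac12\sum_{e\in E_\partial}w_e
-\frac12\sum_th_t(w).$$
Suppose $w$ is the weight vector of a normal surface. The surface has
$\frac12\sum_{e\subset f}w_e$ arcs in a face $f$, and
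$\frac12(\sum_{e\subset t}w_e-h_t(w))$ discs in $t$. So $\chi(w)$ is its Euler
characteristic.

\begin{lemma}\label{chi}
Suppose that $w\in\Q^E$ restricts to $w^\lambda$, and that each maximum $h_t(w)$ is
attained at least twice. Then $\chi(w)\le0$. Moreover, $\chi(w)<0$ unless $K$ is a
cable with cabling slope $s$.
\end{lemma}

\begin{proof}
In each tetrahedron, $w$ is a nonnegative multiple of one quadrilateral plus a
rational combination of triangles. Multiply $w$ by a suitable positive integer $m$
and add sufficiently many copies of all vertex links, which are discs. The result is
the weight vector of a normal surface $S$. Its boundary consists of $m$ copies of
$\lambda$ and of one small circle for each added link. If a component $S'$ of $S$
contains $\nu(S')$ small circles, then
$$m\chi(w)=\sum_{S'}\bigl(\chi(S')-\nu(S')\bigr).$$
There is no normal sphere, no projective plane in $S^3$, and no disc bounded by
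$\lambda$. So all summands are $\le0$.

If $\chi(w)=0$, a component containing a copy of $\lambda$ is an annulus or a
M\"obius band without small circles. Doubling in the second case, we get a normal
annulus bounded by two copies of $\lambda$. It is incompressible and, by Lemma
\ref{tri}, not boundary--parallel. An essential annulus of non--meridional slope in
a knot exterior is a cabling annulus \cite[Lemma 15.26]{BZ}.
\end{proof}

\section{Quantum Ptolemy relations}\label{ptolemy}

\subsection{Tangles ending on sinks}\label{sinks}
Let $B\subset S^3\setminus K$ be a ball made of small balls around the vertices of
$\cT$, joined by thin tubes outside $X$. For each vertex $v$ choose an open disc
$D_v\subset\partial B$ containing the link of $v$. We call it a {\em sink}. By
F\'ary's theorem we can identify $D_v$ with $\R^2$ so that the triangles of the link
are straight. Let $p_{v,e}\in D_v$ be the point of the edge $e$.

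Fix an auxiliary framed tangle $\tau_0$ in $S^3\setminus B$, away from $X$ and from
the sinks. Let $\tau$ be a framed tangle near $X$ with ends on the sinks. Suppose
first that the ends are in standard position: on a fixed segment of each sink, with
framing normal to it. The Kauffman bracket functor assigns to $\tau\cup\tau_0$ a
vector in a tensor power of $V=\C^2[[h]]$. We multiply the factors belonging to $D_v$
in the quantum plane, that is, in the tensor algebra of $V$ modulo the invariant
vector of $V\otimes V$. Let $x_v,y_v$ be its generators. The result $\la\tau\ra$ is a
power series in $h$ whose coefficients are polynomials in the $x_v,y_v$, with values
in the tensor factors belonging to $\tau_0$.

The value $\la\tau\ra$ satisfies the Kauffman relations. It vanishes if a trivial
arc joins two adjacent ends on a sink. Hence exchanging two adjacent ends multiplies
it by $A^{\pm1}$. We orient the charts so that a counterclockwise exchange gives $A$.
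A full counterclockwise turn of the framing at one end then gives $-A^3$.
Consequently $\la\tau\ra$ extends uniquely to arbitrary positions of the ends in such
a way that a motion of the ends multiplies it by
\begin{equation}\label{phase}
A^{\theta/\pi}A^{3\varphi/2\pi}e^{i\varphi/2}.
\end{equation}
Here $\theta$ is the total rotation of the lines joining pairs of ends on a common
sink, and $\varphi$ is the total rotation of the framing vectors. We number the edge
types of each tetrahedron so that $1,2,3$ is counterclockwise at each of its corners.

Trivialize a thin tube around each edge, isometrically at its two ends. For
$k\in\Z_{\ge0}^E$, let $\Gamma_k$ consist of $k_e$ parallel strands with constant
framing in the tube of each $e$. By $\la\Gamma_k\ra$ we mean the limit as the tubes
shrink. It does not depend on the positions or framing directions of the strands in
a tube, because the factors \eqref{phase} at the two ends cancel.

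\begin{lemma}\label{poly}
One has $\la\Gamma_k\ra=\prod_ec_e^{k_e}\sum_{j\ge0}h^jP_j(k)$. Here $c_{vv'}$ is a
nonzero multiple of $x_vy_{v'}-y_vx_{v'}$, and $P_j$ is a polynomial in $k$ whose
coefficients are polynomials in the $x_v$, $y_v$ and $c_e^{-1}$. If $\tau_0$ is
empty, then $P_0=1$.
\end{lemma}

\begin{proof}
Families of the stated form are preserved by power series in $h$ whose coefficients
are differential operators with polynomial coefficients. In the monomial basis,
$U_h(sl_2)$ acts on the quantum plane by such operators. The product of the quantum
plane is such an operator followed by restriction to the diagonal.

First give every end of every edge its own quantum plane. The image of $k$ nested
cups is $\mathcal D^k1$, where $\mathcal D=c+h\mathcal D_1+\cdots$ adds one cup and
$c=\pm(xy'-yx')$. Write $\mathcal D^k1=c^k\sum h^jP_j(k)$. Then
$$P_j(k+1)-P_j(k)=c^{-k-1}\sum_{i\ge1}\mathcal D_i\bigl(c^kP_{j-i}(k)\bigr),$$
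so $P_j$ is a polynomial in $k$ by induction on $j$.

In standard position, $\Gamma_k\cup\tau_0$ is a cable of a fixed tangle. Up to a sign
for each strand, its value is obtained as follows. One applies the universal
$U_h(sl_2)$--invariant of that tangle (see \cite{Ha2}) to the nested cups, and then
multiplies the quantum planes at each sink. These operations do not depend on $k$.
They preserve the stated form, because the two ends of an edge lie on different
sinks. Finally, passing to standard position contributes a constant for each strand,
and $A$ to the power of a quadratic polynomial in $k$.
\end{proof}

Let $\V$ be the $\K$--vector space with basis $|k\ra$, $k\in\Z^E$. The formula of
Lemma \ref{poly} makes sense for all $k\in\Z^E$. It defines a linear map
$F=F_{\tau_0}$ on $\V$, with $F|k\ra=\la\Gamma_k\ra$ for $k\ge0$.

\subsection{Operators}
Consider pairs $u=(a,\ell)$, where $a\in\Z^E$ is the {\em shift} and $\ell$ is a real
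affine function on $\R^E$, with linear part $\dot\ell$. Pairs are added
componentwise, and an affine function is a pair with shift $0$. Put
$$A^u|k\ra=A^{\ell(k+a/2)}|k+a\ra,\qquad [u,u']=\dot\ell(a')-\dot\ell'(a).$$
Then $A^uA^{u'}=A^{[u,u']/2}A^{u+u'}$.

\begin{proposition}\label{ops}
There are pairs $\zeta_{t,j}$ with shift $a_{t,j+1}-a_{t,j+2}$, pairs $\eta_e$ with
shift $\delta_e$ for $e\in E_\partial$, and constants $\omega_{t,j}\in\C^*$, with
the following properties.

{\rm (a)} $[\zeta_{t,j},\zeta_{t,j+1}]=-4$ and $\sum_j\zeta_{t,j}=2$. Moreover,
$[\zeta_{t,j},\zeta_{t',j'}]=0$ for $t\ne t'$, and $[\eta_e,\zeta_{t,j}]=0$.

{\rm (b)} Put $X_{t,1}=A^{-\zeta_{t,2}}$, $X_{t,2}=A^{\zeta_{t,1}}$, $X_{t,3}=1$ and
$R_t=\sum_j\omega_{t,j}X_{t,j}$. Then $F_{\tau_0}\circ R_t=0$ for every $\tau_0$.

{\rm (c)} Let $Z_e$ be the sum of the $\zeta_{t,j}$ such that $e$ has type $j$ in
$t$. Then $Z_e=4k_e+4$ for every interior edge $e$. For $e\in E_\partial$ the shift
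of $Z_e$ lies in $\Z^{E_\partial}$.
\end{proposition}

The proof is a computation with angles, given in the Appendix. Note that
$X_{t,j}$ has shift $a_{t,j}-a_{t,3}$, and that
$X_{t,j+1}X_{t,j+2}^{-1}=A^{\zeta_{t,j}}$. Define
$$\Lambda=\sum_{e\in E_\partial}w^\lambda_e\,(4k_e+2-Z_e),\qquad \cL=A^\Lambda .$$
By (a), $[Z_e,\zeta_{t,j}]$ is $4$ times the $e$--coordinate of the shift of
$\zeta_{t,j}$. Hence $[\Lambda,\zeta_{t,j}]=0$. Also
$[\Lambda,\eta_e]=4w_e^\lambda$. The shift of $\Lambda$ lies in $\Z^{E_\partial}$,
and it is orthogonal to $w^\lambda$ because $[\Lambda,\Lambda]=0$.

\begin{lemma}\label{closure}
Let $w$ be as in Lemma \ref{chi}. Let $j(t)$ minimize $\la a_{t,j},w\ra$, and put
$x_t=h_t(w)-\la a_{t,j(t)},w\ra$. If $m$ and all $mx_t$ are integers, then
$$\cL^m=q^{m(\la k,w\ra+\chi(w))}\prod_tA^{mx_t\zeta_{t,j(t)}},$$
and the factors on the right commute.
\end{lemma}

\begin{proof}
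By (a) we have
$$\sum_{e\in E}w_eZ_e=\sum_{t,j}\la a_{t,j},w\ra\zeta_{t,j}
=\sum_t\bigl(2h_t(w)-x_t\zeta_{t,j(t)}\bigr).$$
By (c) this gives $\Lambda=4\la k,w\ra+4\chi(w)+\sum_tx_t\zeta_{t,j(t)}$. The terms
commute, since the shift of $\zeta_{t,j(t)}$ is orthogonal to $w$.
\end{proof}

\section{Elimination of the interior edges}\label{elim}

\subsection{A relation on the boundary}

\begin{proposition}\label{bfun}
There are a good polynomial $b$, and a linear combination $x'$ of vectors $|k\ra$
with $k\in\Z^{E_\partial}$ and $\la k,w^\lambda\ra<0$, such that
$b(\cL)|0\ra-x'\in\sum_tR_t\V$.
\end{proposition}

\begin{proof}
Let $\Omega_0=\{k\in\Z^{E_\partial}:\la k,w^\lambda\ra\le0\}$. Let $R$ be the span of
the operators $A^{\sum k_e\eta_e}$ with $k\in\Omega_0$. It is a skew polynomial ring
over a quantum torus, hence Noetherian. Choose an edge $e_0$ with
$w^\lambda_{e_0}=1$ and put $y=A^{-\eta_{e_0}}$. Then $yR=Ry$ and
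$\cL y=q^{-1}y\cL$. Both $R$ and $\cL$ act on $G=\V/\sum_tR_t\V$. By Lemma
\ref{noether} it suffices to find a finitely generated, $\cL$--stable $R$--submodule
$N\subset G$ containing $|0\ra$, with $b(\cL)N\subset yN$ for some good $b$.

{\em The complex.} Let $\mathbf T$ be the set of tetrahedra and $\epsilon_t$ the
basis of $\Z^{\mathbf T}$. Let $\Omega\subset\Z^E\times\Z^{\mathbf T}$ be the monoid
generated by $\Omega_0$ and the elements $g_{t,j}=(a_{t,j}-a_{t,3},\epsilon_t)$. We
call the second component the degree. Let $J=(J_t)$ be a family of nonempty subsets
of $\{1,2,3\}$. For a set $\Omega'$, write
$\Omega'_J=\Omega'+\sum_t\sum_{j\in J_t}\Z g_{t,j}$. For an ideal
$\Omega'\subset\Omega$ put
$$\cC(\Omega')=\bigoplus_{I\subset\mathbf T}\ \bigoplus_J\
\operatorname{span}\Bigl\{|k\ra:\bigl(k,-\textstyle\sum_{t\in I}\epsilon_t\bigr)
\in\Omega'_J\Bigr\}.$$
The summand $(I,J)$ is placed in cohomological degree $\sum_t(|J_t|-1)-|I|$. The
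differential is the sum, with the usual signs, of two parts. The \v Cech part
consists of the inclusions which enlarge one $J_t$. The Koszul part removes $t$ from
$I$ and applies $R_t$. The $R_t$ commute with each other, with $R$ and with $\cL$.
So $\cC(\Omega')$ is a complex of $R$--modules on which $\cL$ acts.

For fixed $I$, the \v Cech part of $\cC(\Omega)$ computes the cohomology of a twist
of the coherent sheaf defined by the commutative ring $\K[\Omega]$ on
$(\mathbb P^2)^{\mathbf T}$ over $\K[\Omega_0]$. By Serre's finiteness theorem this
cohomology is finitely generated over $\K[\Omega_0]$. It is graded by $k$, and on
each graded piece the monomials of $R$ and of $\K[\Omega_0]$ act in the same way up
to nonzero scalars. So it is finitely generated over $R$. Filtering by $|I|$, we see
that $H^0(\cC(\Omega))$ is finitely generated over $R$.

Projection to the summand with $I=\emptyset$ and all $J_t=\{3\}$ induces a map
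$H^0(\cC(\Omega))\to G$. Let $N$ be its image. Placing $|0\ra$ in every summand with
$I=\emptyset$ and all $|J_t|=1$ gives a cocycle, so $|0\ra\in N$. Since
$\cC(\Omega-\delta_{e_0})=y\,\cC(\Omega)$, the long exact sequence reduces the
proposition to the following claim: {\em a good polynomial in $\cL$ annihilates the
cohomology of $\cC(\Omega)/\cC(\Omega-\delta_{e_0})$.}

{\em Proof of the claim.} The graded module
$\K[\Omega]/\K[\Omega-\delta_{e_0}]$ has a finite filtration by shifted quotients of
$\K[\Omega]$ by graded primes. In other words, there is a chain of ideals from
$\Omega-\delta_{e_0}$ to $\Omega$ whose successive differences have the form
$g+\Phi$. Here $g\in\Omega$, and $\Phi$ is a face of $\Omega$ not containing
$-\delta_{e_0}$. We filter by this chain and then by $J$. Products of good
polynomials are good, so it suffices to treat one graded piece.

Such a piece is zero unless $g_{t,j}\in\Phi$ for all $j\in J_t$. In that case it is
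the Koszul complex of the $R_t$ on the span of $g+\Phi_J$, where $X_{t,j}$ acts as
zero if $g_{t,j}\notin\Phi$. Choose $j_t\in J_t$. Then $X_{t,j_t}$ acts invertibly.
So the piece is the Koszul complex of the commuting operators $R_tX_{t,j_t}^{-1}$ on
the degree zero part of that span.

The face $\Phi$ is the zero set of a rational linear form $\phi$ with $\phi\le0$ on
$\Omega$. This form vanishes on the units of $\Omega_0$ and is negative on
$-\delta_{e_0}$. After scaling, $\phi(k,0)=\la k,w\ra$, where $w$ restricts to
$w^\lambda$. Moreover, $g_{t,j}\in\Phi$ exactly when $\la a_{t,j},w\ra=h_t(w)$.

If for some $t$ there is only one such $j$, then $R_tX_{t,j_t}^{-1}$ is a nonzero
scalar and the piece is acyclic. Otherwise $w$ satisfies the hypotheses of Lemma
\ref{chi}. For each $t$ with $x_t>0$, the operator $R_tX_{t,j_t}^{-1}$ has the form
$\omega+\omega'A^{\pm\zeta_{t,j(t)}}$ with $\omega,\omega'\in\C^*$. So this
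$A^{\pm\zeta_{t,j(t)}}$ acts on the cohomology as $-\omega/\omega'$. On the degree
zero part, $\la k,w\ra$ is the constant $\phi(g)\le0$. Apply Lemma \ref{closure},
after moving the factors with the minus sign to the left. We get
$$\cL^m=c\,q^{m\rho},\qquad c\in\C^*,\quad\rho=\phi(g)+\chi(w),$$
on the cohomology. By Lemma \ref{chi}, the polynomial $x^m-cq^{m\rho}$ is good.
\end{proof}

\subsection{Proof of Proposition \ref{recursion}}\label{closing}
Choose $k^0\in\Z^{E_\partial}$ with all entries large, and put
$d_0=\la k^0,w^\lambda\ra$. Applying $A^{\sum k^0_e\eta_e}$ to Proposition
\ref{bfun} gives a vector
\begin{equation}\label{rel}
x=b(q^{-d_0}\cL)|k^0\ra-x'',
\end{equation}
which is annihilated by every $F_{\tau_0}$. It involves only vectors $|k\ra$ with
$k\in\Z_{\ge0}^{E_\partial}$, and $x''$ involves only those with
$\la k,w^\lambda\ra<d_0$. The values of $F_{\tau_0}$ are graded by the numbers of
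ends on the sinks, and $\cL$ preserves these numbers. So we may assume that they are
the same for all terms of $x$.

We close these tangles in a collar of $T$. Attach a Jones--Wenzl idempotent to each
sink from inside $B$. Join the free ends in pairs by $d'$ {\em closing arcs} outside
$X$, to be chosen below. Each of them projects to a path crossing $\Theta$ once, at a
point where $\lambda$ passes once. With the normalization \eqref{phase}, this turns
$\Gamma_k$ into a skein $Q_k$ on $T$, and $x$ into a skein $Q$. It has the form
\eqref{Q} with $d=d_0+d'$.

The idempotents factor through the quantum planes. Hence the bracket of $Q$ together
with any number of parallels of $K$ is a linear function of $F_{\tau_0}(x)$, where
$\tau_0$ consists of these parallels and the closing arcs. Therefore $QJ_K=0$.

Let $p^0$ be the coefficient $p_d$ of $Q_{k^0}$. This skein meets
$\lambda_i\times[0,1]$ in $d_i$ points, where $d_1+d_2=d$. Only one class $\delta$
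satisfies $|\delta\cdot\lambda_i|\le d_i$ and $\delta\cdot\lambda=d$. So $p^0$ is a
scalar times a power of $\sL$.

We now choose the closing arcs so that this scalar is nonzero. It suffices to do so
at $A=1$. There a skein is evaluated on diagonal representations of $\pi_1T$ by
tensor contraction (with signs fixed by a spin structure \cite{Ba}), and the
idempotents become symmetrizers. Trivialize the holonomy over the disc
$T\setminus\Theta$. An edge $e=vv'$ contributes
$$\pm\bigl(\xi_e^{-1}x_vy_{v'}-\xi_ey_vx_{v'}\bigr)^{k^0_e},$$
where the eigenvalue $\xi_e$ has degree $\pm w_e^\lambda$ in $\sM$, and $\xi_e=1$ if
$w^\lambda_e=0$. So the coefficient of $\sM^{d_0}$ in the product is a nonzero
polynomial, of equal degree in the $x$'s and the $y$'s. Pick one of its monomials and
pair its factors $x_v$ with its factors $y_{v'}$. For each pair take a closing arc
from $v$ to $v'$, crossing $\Theta$ in the direction for which its term of top degree
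is $\partial_{x_v}\partial_{y_{v'}}$. The contraction in top degree then extracts a
nonzero multiple of the coefficient of the chosen monomial. Thus $p^0\ne0$.

For $m\ge1$, let $G_m|k\ra$ be the coefficient of $z^{m-1+d}$ in $Q_kz^{m-1}$,
computed in the solid torus $Y$ of Section \ref{torus}. By \eqref{top} we have
$G_m|k^0\ra\ne0$ and $G_m(x'')=0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{disc}
There is $c\in\C^*$, independent of $m$, such that
$G_m\cL^i|k^0\ra=(c\,q^{d_0+m})^i\,G_m|k^0\ra$ for $0\le i\le\deg b$.
\end{lemma}

By \eqref{top} and \eqref{rel} we get $p_d(-q^{m/2})=b(cq^m)\,p^0(-q^{m/2})$ for all
$m\ge1$. Hence $p_d(\sL)=b(c\sL^2)\,p^0(\sL)$. \qed

\section{Applications}

\subsection{Cables}
In this section $p,p'>0$. We normalize $\Delta_K$ to be a polynomial with
$\Delta_K(0)\ne0$ and $\Delta_K(1)=1$.

\begin{lemma}\label{iscable}
Suppose that $\ord J_C(n)\ge-\kappa(n^2-1)/4$ for odd $n\ge2r-1$, and that
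$p>\kappa r$. Then $\ord J_{C_{p,r}}(n)=-pr(n^2-1)/4$ for odd $n$. Every knot $K$
with $J_K=J_{C_{p,r}}$ is a cable with cabling slope $pr$.
\end{lemma}

\begin{proof}
For odd $n$ the index $j$ in \eqref{cable} is an integer. The term with $j=0$ is
$1$. Any other term has order at least $(p/r-\kappa)((2rj+1)^2-1)/4>0$. This proves
the first statement, and it shows that $K$ is nontrivial. Now apply Theorem
\ref{annulus} to the mirror image of $K$, with $s=-pr$ and $\beta=0$.
\end{proof}

\begin{lemma}\label{alex}
Suppose that $C_{p,r}$ and $C'_{p',r'}$ have the same Alexander polynomial, that
$pr=p'r'$, and that $(p',r')\ne(p,r)$. If $\Delta_C=1$, then $(p',r')=(r,p)$.
Otherwise $\Delta_C$ has degree at least $p/2-1$.
\end{lemma}

\begin{proof}
The common polynomial is
$$\frac{(1-t^{pr})(1-t)}{(1-t^p)(1-t^r)}\,\Delta_C(t^r)=
\frac{(1-t^{pr})(1-t)}{(1-t^{p'})(1-t^{r'})}\,\Delta_{C'}(t^{r'}).$$
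The left side does not vanish at a primitive $r$--th root of unity, so $r$ divides
$p'$ or $r'$. Likewise $r'$ divides $p$ or $r$. Since $r\ne r'$, co--primality leaves
only $p'=ar$ and $p=ar'$, where $a,r,r'$ are pairwise co--prime.

The equation now shows that $(1+t+\dots+t^{a-1})\Delta_C(t)$ is a polynomial in
$t^{r'}$. If $a=1$, then $(p',r')=(r,p)$, and $\Delta_C$ is $1$ or has degree at
least $p$. If $a\ge2$, then $\Delta_C$ vanishes at every product of a nontrivial
$a$--th root of unity and a nontrivial $r'$--th root of unity. Its degree is then at
least $(a-1)(r'-1)$, which is positive and at least $p/2-1$.
\end{proof}

\begin{lemma}\label{inject}
If $J_{C_{p,r}}=J_{C'_{p,r}}$, then $J_C=J_{C'}$.
\end{lemma}

\begin{proof}
Put $f=J_C-J_{C'}$. Subtracting the cases $n+1$ and $n-1$ of \eqref{cable} gives
$q^{pn}f(rn+1)=f(rn-1)$. If $f\ne0$, its lowest nonzero coefficient in $h$ is a
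polynomial $f_j$ with $f_j(x+2)=f_j(x)$. So $f_j$ is constant. But $f(1)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{cables}}
The order of $J_C(n)$ is bounded below by a quadratic function, so Lemma
\ref{iscable} applies for large $p$. Thus the knot is $C'_{p',r'}$ with $p'r'=pr$.
For large $p$, Lemma \ref{alex} gives $(p',r')=(p,r)$, and Lemma \ref{inject} gives
$J_{C'}=J_C$. \qed

\subsection{Proof of Theorem \ref{main}}
The coefficients in $h$ are polynomials in $n$, so $J_K=J_{K'}$. After taking mirror
images we may assume that $K'=K_i$, and we use induction on $i$. If $i=0$, then
$\deg J_K(n)=(n-1)/2$, and $K$ is trivial by Theorem \ref{annulus}.

Let $i\ge1$. Write $(p,r)=(p_i,r_i)$, $C=K_{i-1}$ and $s_j=p_jr_j$. Lemma
\ref{iscable} applies with $\kappa=1/r$ if $i=1$. By its first statement and
induction, it applies with $\kappa=s_{i-1}$ if $i\ge2$. Hence $K=C'_{p',r'}$ with
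$p'r'=pr$.

If $i=1$, Lemma \ref{alex} gives $\{p',r'\}=\{p,r\}$. Since $U_{p,r}=U_{r,p}$, we may
assume that $(p',r')=(p,r)$. Suppose $i\ge2$. The degrees $g_j$ of $\Delta_{K_j}$
satisfy $g_j=r_jg_{j-1}+(p_j-1)(r_j-1)$, so $g_j<s_j$ for $j\ge1$ by induction. Thus
$g_{i-1}\le s_{i-1}-1<p/2-1$, and Lemma \ref{alex} again gives $(p',r')=(p,r)$.

By Lemma \ref{inject} we have $J_{C'}=J_{K_{i-1}}$. So $C'=K_{i-1}$ and $K=K_i$.
\qed

\subsection{Proof of Theorem \ref{surgery}}
By \cite[Theorem 4]{BL}, the hypothesis implies $J_K=J_{K'}$. Apply Theorem
\ref{main}. \qed

\section*{Appendix}

We write $\doteq$ for equality up to a factor in $\C^*$ that does not depend on $k$
or on the other strands present. We put $\bar k_e=k_e+1$.

For an oriented segment $\gamma$ in $D_v$, let $\angle_v(\gamma)$ be the sum over $e$
of $k_e$ times the variation of $\arg(x-p_{v,e})$ as $x$ runs along $\gamma$. This
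variation is zero when $p_{v,e}$ is an end of $\gamma$. We write $\angle_v(e,e')$ for
the segment from $p_{v,e}$ to $p_{v,e'}$.

Consider a strip with one side on the edge $e=vv'$ and with straight ends in $D_v$
and $D_{v'}$. Its {\em twist} $\sigma\in\R$ is the sum of the angles from a constant
direction of the tube to its two ends. It is determined by continuity, and is zero
for a constant strip. A face $f\supset e$ has a twist $\sigma(f,e)$.

Let $\tau$ be the free side of such a strip, with ends $o_v,o_{v'}$, framed towards
$e$. Push $\tau$ into the tube, and then turn one of its ends around the other $k_e$
strands by the angle $-\sigma$. By \eqref{phase},
\begin{equation}\label{push}
\la\Gamma_k\cup\tau\ra\doteq
A^{\left((k_e+3/2)\sigma-\angle_v(o_v\to p_{v,e})
-\angle_{v'}(o_{v'}\to p_{v',e})\right)/\pi}\la\Gamma_{k+\delta_e}\ra .
\end{equation}
If further strands are present, their ends enter $\angle$ with weight $1$.

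\subsection*{Proof of Proposition \ref{ops}}
{\em The relation.} Fix $t$. Its corner at $v$ is a Euclidean triangle with vertices
$p_1,p_2,p_3$ and angles $\alpha_1,\alpha_2,\alpha_3$, indexed by type. Choose a point
$o_v$ inside it. Choose arguments $\psi_{v,j}$ of $p_j-o_v$, increasing in $j\in\Z$,
with $\psi_{v,j+3}=\psi_{v,j}+2\pi$. Let $\tau_j$ consist of two strands in $t$ with
ends $o_v$, parallel to the edges of type $j$ and framed towards them. Turning the
framing at each $o_v$ by $-\psi_{v,j}$ gives tangles $\tau'_j$ with common framed
ends. They satisfy $\tau'_{j+3}=A^{-12}\tau'_j$.

The skein space of a ball with four ends has dimension $2$. So there is a relation
$\sum_{j=1}^3c_j\tau'_j=0$, unique up to scale, and all $c_j$ are nonzero. A rotation
of order three of the tetrahedron, followed by a common turn of the framings, sends
$\tau'_j$ to $\tau'_{j+1}$. Hence the $c_j$ form a geometric progression whose ratio
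has cube $A^{12}$, and we may take $c_j\doteq A^{4j}$. Now \eqref{push} gives
$$\sum_{j=1}^3\omega_jA^{\ell_j(k)}\la\Gamma_{k+a_j}\ra=0\qquad(k\ge0),$$
where $\omega_j\in\C^*$ and
$$\pi\ell_j=4\pi j-\sum_v\Bigl(\tfrac32\psi_{v,j}+\angle_v(o_v\to p_j)\Bigr)
+\sum_{e\text{ of type }j}\bigl(k_e+\tfrac32\bigr)\sigma_e .$$
Here $\sigma_e$ is the twist of the strip between $e$ and $\tau_j$. By Lemma
\ref{poly}, each coefficient in $h$ of this relation is a polynomial identity in $k$.
So it holds for $F$ at all $k\in\Z^E$.

Define $u_j$ and $\zeta_j$ by $A^{u_j}|k\ra=A^{\ell_j(k)}|k+a_j\ra$ and
$A^{\zeta_j}=A^{u_{j+1}}A^{-u_{j+2}}$, with indices modulo $3$. Multiplying
$\sum\omega_jA^{u_j}$ on the right by $A^{-u_3}$ gives (b).

{\em Commutators.} The number $-\pi[u_j,u_{j+1}]$ is the sum over the four corners
of the angles at $p_j$ and $p_{j+1}$ in the triangle $o_vp_jp_{j+1}$. Hence
$[\zeta_j,\zeta_{j+1}]=\sum_i[u_i,u_{i+1}]=-4$. The identity
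$A^{\zeta_3}A^{\zeta_1}A^{\zeta_2}=1$ then gives $\sum\zeta_j=2$.

For $t\ne t'$, evaluate $\la\Gamma_k\cup\tau_{t,j}\cup\tau_{t',j'}\ra$ by
\eqref{push} in the two possible orders. Take $\tau_0$ empty, so that all values are
nonzero. The tangle pushed first sees the ends of the other one, and these ends do
not depend on the type of the other one. Comparing exponents, we find that
$[u_{t,j},u_{t',j'}]$ is a function of $j$ plus a function of $j'$. Hence
$[\zeta_{t,j},\zeta_{t',j'}]=0$.

For $e\in E_\partial$, take a strand parallel to $e$ outside $X$. Draw its ends far
out in the two charts, along paths outside the links which end in rays. Pushing it
back into the tube defines a pair with shift $\delta_e$. Let $\eta_e$ have this shift
and, as its function, the limit of the linear part as the ends tend to infinity.
Compare the two orders as before. The only terms depending on $j$ are the angles under
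which the segments $o_v\to p_j$ are seen from the far ends, and these tend to $0$. So
$[u_{t,j},\eta_e]$ does not depend on $j$. This proves (a).

{\em Edges.} Moving $o_v$ changes all three $\ell_j$ by the same function. To compute
$\zeta_1$ we may therefore move each $o_v$ onto the side $p_2p_3$, where
$\psi_{v,3}-\psi_{v,2}=\pi$. The affine function of $\zeta_1$ is $\ell_2-\ell_3$
evaluated at $k-(a_2+a_3)/2$. Thus
\begin{equation}\label{zeta}
\pi\zeta_1=2\pi+\sum_v\angle_v(p_2\to p_3)+\sum_{e\text{ of type }2}\bar k_e\sigma_e
-\sum_{e\text{ of type }3}\bar k_e\sigma_e .
\end{equation}
Label the vertices of $t$ so that $01,02,03$ have types $1,2,3$. For a face $01x$,
define a pair $S(01x)$ with shift $\delta_{0x}-\delta_{1x}$ by
\begin{multline*}
\pi S(01x)=\angle_0(0x,01)+\angle_1(01,1x)+\angle_x(0x,1x)\\
+\bar k_{0x}\,\sigma(01x,0x)-\bar k_{1x}\,\sigma(01x,1x).
\end{multline*}
At each of the corners $0$ and $1$ we make two replacements in \eqref{zeta}. First,
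the side $p_2p_3$ is replaced by the path $p_2p_1p_3$. This leaves the remainder
$\alpha_1k_1+\alpha_2k_2+\alpha_3k_3$, where $k_j$ is the weight at $p_j$. Second,
the strips at $p_2$ and $p_3$ are turned to point at $p_1$. This leaves
$-\alpha_2\bar k_2-\alpha_3\bar k_3$. The two remainders add up to
$\alpha_1\bar k_1-\pi$. Therefore
$$\zeta_1=S(012)-S(013)+(\alpha+\alpha')\,\bar k_{01}/\pi,$$
where $\alpha,\alpha'$ are the angles of $t$ at the two ends of the edge $01$.

Summing around an interior edge gives $Z_e=4\bar k_e$. For a boundary edge $e=01$ we
get
\begin{equation}\label{Zb}
Z_e=S(01x)-S(01y)+(\alpha+\alpha')\,\bar k_e/\pi .
\end{equation}
Here $01x$ and $01y$ are the first and the last face in counterclockwise order at the
end $0$, and $\alpha,\alpha'$ are now the total angles of $X$ at the two ends. This
proves (c). \qed

\subsection*{Proof of Lemma \ref{disc}}
Let $\xi_1,\dots,\xi_N$ be the consecutive points where $\lambda$ crosses the edges,
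and let $e_i$ be the edge through $\xi_i$. The arc from $\xi_i$ to $\xi_{i+1}$ lies in
a face $f_i$ and cuts off a vertex $v_i$. Label the two sides of $\lambda$ by $\pm$,
so that in \eqref{Zb} for $e_i$, with $0$ the end on the positive side, the first face
is $f_i$. Let $\varepsilon_i=\pm1$ be the side of $v_i$. Let $\alpha_i^\pm$ be the
total angles at the two ends of $e_i$.

We have $S(10x)=-S(01x)$. Collecting the two terms $S$ that belong to each arc, we
find that $\sum_iZ_{e_i}$ has shift
$\sum_i\varepsilon_i(\delta_{e_{i+1}}-\delta_{e_i})$, and
\begin{multline}\label{sumZ}
\pi\sum_iZ_{e_i}=\sum_i(\alpha_i^++\alpha_i^-)\bar k_{e_i}\\
+\sum_i\varepsilon_i\Bigl(-2\angle_{v_i}(e_i,e_{i+1})
+\bar k_{e_{i+1}}\sigma(f_i,e_{i+1})-\bar k_{e_i}\sigma(f_i,e_i)\Bigr).
\end{multline}

Extend the meridian disc of $Y$ across the collar of $T$. Identify it with a plane in
which $\lambda$ is a convex polygon with vertices $\xi_i$ and interior angles
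$\gamma_i$. The $m-1$ cores pass inside the polygon, and the closing arcs pass
outside. Cut along this disc. A returning arc lowers the degree in $z$, so for $G_m$
the two sides $D_\pm$ of the disc behave as sinks. Their charts are mirror images of
each other.

Hence $G_m$ extends to graphs in which the pieces of the cut edges have independent
weights, with the same total weight on $D_+$ and $D_-$ as before. Formula
\eqref{push} holds for these pieces. Call the weights {\em diagonal} if they are
constant along each edge. For diagonal weights the factors \eqref{phase} on $D_+$ and
$D_-$ cancel, and we recover $G_m|k\ra$.

The part of $f_i$ between $v_i$ and the $i$--th arc is a triangle, possibly divided
in two by a parallel arc. A strand running through one of these regions can be pushed
to $e_i$ or to $e_{i+1}$. Comparing the two results by \eqref{push} gives a pair $u$
with $G_mA^u\doteq G_m$ on large weights. The constant does not depend on $m$. Since
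$G_m|k^0\ra\ne0$, all these pairs commute. Let $\Pi_i$ be their sum over the regions
between $v_i$ and the $i$--th arc. On diagonal weights its affine function is given by
$$\pi\Pi_i=-\angle_{v_i}(e_i,e_{i+1})-\varepsilon_i\angle_{D_+}(\xi_i\to\xi_{i+1})
+\bar k_{e_{i+1}}\sigma_{i+1}^{\varepsilon_i}(f_i)
-\bar k_{e_i}\sigma_i^{\varepsilon_i}(f_i).$$
Here $\sigma_i^\pm(f)$ is the twist of $f$ along the part of $e_i$ on the side $\pm$
of $\xi_i$, so that $\sigma(f,e_i)=\sigma_i^+(f)+\sigma_i^-(f)$.

Put $\Pi=2\sum_i\varepsilon_i\Pi_i$. Its shift is diagonal and equals
$\sum_i(\varepsilon_{i-1}-\varepsilon_i)\delta_{e_i}$, which is the shift of
$\sum_iZ_{e_i}$. Write $\upsilon_i=\sigma_i^+-\sigma_i^-$. Subtracting from
\eqref{sumZ} gives
$$\pi\Bigl(\sum_iZ_{e_i}-\Pi\Bigr)=2\sum_i\angle_{D_+}(\xi_i\to\xi_{i+1})
+\sum_i\bar k_{e_i}\bigl(\alpha_i^++\alpha_i^-
+\upsilon_i(f_i)-\upsilon_i(f_{i-1})\bigr).$$
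Turning from $f_i$ to $f_{i-1}$ through $Y$ changes $\sigma_i^+$ by
$\alpha_i^+-\gamma_i$, and $\sigma_i^-$ by $\gamma_i-\alpha_i^-$. So the last sum
equals $2\sum_i\gamma_i\bar k_{e_i}$. In $D_+$ this turn is clockwise, so the polygon
is traversed clockwise there, and
$$\sum_i\angle_{D_+}(\xi_i\to\xi_{i+1})=-\sum_i\gamma_ik_{e_i}-2\pi(m-1).$$
Since $\sum\gamma_i=(N-2)\pi$, we obtain $\sum_iZ_{e_i}-\Pi=2N-4m$. Thus, on diagonal
weights with $\la k,w^\lambda\ra=d_0$,
$$\Lambda=4d_0+2N-\sum_iZ_{e_i}=4(d_0+m)-\Pi .$$
Hence $G_m\cL\doteq q^{d_0+m}G_m$. All weights that occur in applying $\cL$ at most
$\deg b$ times stay within a distance from $k^0$ that does not depend on $k^0$. So
they are positive when $k^0$ is large. \qed

\begin{thebibliography}{GHRS}

\bibitem[Ba]{Ba} J. Barrett, {\em Skein spaces and spin structures}, Math. Proc.
Cambridge Philos. Soc. 126 (1999).

\bibitem[BG]{BG} D. Bar-Natan, S. Garoufalidis, {\em On the Melvin--Morton--Rozansky
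conjecture}, Invent. Math. 125 (1996).

\bibitem[BHS]{BHS} J. Baldwin, Y. Hu, S. Sivek, {\em Khovanov homology and the
cinquefoil}, J. Eur. Math. Soc. 27 (2025).

\bibitem[BJ]{BJ} J. Brown, D. Jordan, {\em Parabolic skein modules},
arXiv:2505.14836.

\bibitem[BL]{BL} A. Beliakova, T. T. Q. L\^e, {\em Integrality of quantum 3--manifold
invariants and a rational surgery formula}, Compos. Math. 143 (2007).

\bibitem[BS]{BS} J. Baldwin, S. Sivek, {\em Khovanov homology detects the trefoils},
Duke Math. J. 171 (2022).

\bibitem[BZ]{BZ} G. Burde, H. Zieschang, {\em Knots}, 2nd ed., de Gruyter, 2003.

\bibitem[CC]{CC} A. Carmi, E. Cohen, {\em The Jones--Vassiliev polynomial and
asymptotically almost-sure unknot detection}, arXiv:2606.22410.

\bibitem[Di]{Di} T. Dimofte, {\em Quantum Riemann surfaces in Chern--Simons theory},
Adv. Theor. Math. Phys. 17 (2013).

\bibitem[EN]{EN} D. Eisenbud, W. Neumann, {\em Three-dimensional link theory and
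invariants of plane curve singularities}, Ann. of Math. Studies 110, 1985.

\bibitem[FG]{FG} C. Frohman, R. Gelca, {\em Skein modules and the noncommutative
torus}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[FGL]{FGL} C. Frohman, R. Gelca, W. Lofaro, {\em The A-polynomial from the
noncommutative viewpoint}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem[Ga1]{Ga1} S. Garoufalidis, {\em Difference and differential equations for
the colored Jones function}, J. Knot Theory Ramifications 17 (2008).

\bibitem[Ga2]{Ga2} S. Garoufalidis, {\em The degree of a $q$-holonomic sequence is a
quadratic quasi-polynomial}, Electron. J. Combin. 18 (2011).

\bibitem[GHRS]{GHRS} S. Garoufalidis, C. Hodgson, J. H. Rubinstein, H. Segerman,
{\em 1-efficient triangulations and the index of a cusped hyperbolic 3-manifold},
Geom. Topol. 19 (2015).

\bibitem[GY]{GY} S. Garoufalidis, T. Yu, {\em A quantum trace map for 3-manifolds},
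arXiv:2403.12424.

\bibitem[Ha1]{Ha1} K. Habiro, {\em A unified Witten--Reshetikhin--Turaev invariant
for integral homology spheres}, Invent. Math. 171 (2008).

\bibitem[Ha2]{Ha2} K. Habiro, {\em Bottom tangles and universal invariants}, Algebr.
Geom. Topol. 6 (2006).

\bibitem[JR]{JR} W. Jaco, J. H. Rubinstein, {\em 0-efficient triangulations of
3-manifolds}, J. Differential Geom. 65 (2003).

\bibitem[Kal]{Kal} E. Kalfagianni, {\em The strong slope conjecture and torus knots},
J. Math. Soc. Japan 72 (2020).

\bibitem[Kas]{Kas} M. Kashiwara, {\em B-functions and holonomic systems}, Invent.
Math. 38 (1976).

\bibitem[KM]{KM} P. Kronheimer, T. Mrowka, {\em Khovanov homology is an
unknot-detector}, Publ. Math. IH\'ES 113 (2011).

\bibitem[KT]{KT} E. Kalfagianni, A. Tran, {\em Knot cabling and the degree of the
colored Jones polynomial}, New York J. Math. 21 (2015).

\bibitem[LLS]{LLS} J. Li, Y. Li, H.-Y. Sun, {\em Whitehead doubles and the failure of
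the AJ conjecture}, arXiv:2611.24826.

\bibitem[LP]{LP} T. T. Q. L\^e, J. Paprocki, {\em On Kauffman bracket skein modules
of marked 3-manifolds and the Chebyshev--Frobenius homomorphism}, Algebr. Geom.
Topol. 19 (2019).

\bibitem[MM]{MM} P. Melvin, H. Morton, {\em The coloured Jones function}, Comm. Math.
Phys. 169 (1995).

\bibitem[Mo]{Mo} H. Morton, {\em The coloured Jones function and Alexander polynomial
for torus knots}, Math. Proc. Cambridge Philos. Soc. 117 (1995).

\bibitem[Mu]{Mu} G. Muller, {\em Skein and cluster algebras of marked surfaces},
Quantum Topol. 7 (2016).

\bibitem[NZ]{NZ} W. Neumann, D. Zagier, {\em Volumes of hyperbolic three-manifolds},
Topology 24 (1985).

\bibitem[PP]{PP} S. Panitch, S. Park, {\em 3d quantum trace map}, arXiv:2403.12850.

\end{thebibliography}

\end{document}
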